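\documentclass[a4paper,11pt]{elsarticle}
\usepackage{fullpage,microtype}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage{hyperref}
\usepackage{cleveref}

\declaretheorem[name=Theorem]{thm}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\crefname{thm}{Theorem}{Theorems}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{frontmatter}
\title{Modulus of continuity bounds and the sharp fundamental gap in variable positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The first two Dirichlet eigenvalues of a convex domain of diameter $D$ in Euclidean space or the round sphere differ by at least $3\pi^2/D^2$. We extend this inequality, with its sharp constant, to variable curvature in every dimension. On any closed manifold of positive sectional curvature it holds for all convex domains with large first eigenvalue, and hence for all small ones. On spheres with a nearly round metric it holds for every convex domain. Under non-negative curvature it can fail at arbitrarily small scales. Ground states need not be log-concave in this setting. We instead prove a modulus of concavity with correction terms, and use it to control the decay of oscillations under the heat equation.
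\end{abstract}
\end{frontmatter}

\section{Introduction}
This paper concerns the low Dirichlet spectrum of convex domains in a Riemannian manifold $(M,g)$ of dimension $n\geq2$. A \textit{convex domain} is a nonempty, relatively compact open set $\Omega\neq M$ in which any two points are joined by a minimizing geodesic of $M$ that stays in $\Omega$. Its eigenvalues are $\lambda_1<\lambda_2\leq\dots$, and its \textit{fundamental gap} is $\gamma=\lambda_2-\lambda_1$. Andrews and Clutterbuck \cite{AC} proved the fundamental gap conjecture in $\R^n$:
\begin{equation}\label{eq:FG}
\gamma\geq\frac{3\pi^2}{D^2},\qquad D=\diam\Omega .
\end{equation}
The same inequality holds on round spheres \cite{SWW,HW,DSW}. On the other hand, Khan and Nguyen \cite{KN} showed that one negatively curved tangent plane is enough to make $\gamma D^2$ arbitrarily small. The remaining question is what happens when the curvature is positive but not constant, as on $\mathbb{CP}^m$ or an ellipsoid \cite{KNTW,KTW}.

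Our starting point is the scheme that Jarret and Jordan \cite{JJ}, following \cite{AC}, used for graph Laplacians. The ratio of the two lowest eigenfunctions solves a heat equation, and its oscillations decay at the rate $\gamma$. A modulus of continuity bounds this rate by a one-dimensional problem. The only input is a modulus of concavity for the logarithm of the ground state.

In variable curvature this input is the obstacle. Log-concavity, and with it a gap bound, is known on surfaces under conditions on the curvature and its derivatives \cite{KNTW,KTW}. It is also known in $\mathbb{CP}^m$ under stronger convexity assumptions on the boundary \cite{Xia1,Cho}. See \cite{KT} for conformally flat metrics, where convexity is measured in a different metric. However, Hsu \cite{Hsu} showed that log-concavity fails in $\mathbb{CP}^m$, and Xia \cite{Xia2} showed that it fails on small convex domains of every manifold of dimension $n\geq3$ and non-constant curvature.

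In \Cref{sec:main} we show that \cref{eq:FG} survives this failure.

\begin{restatable}{thm}{mainthm}\label{thm:main}
Let $(M,g)$ be a closed connected manifold of dimension $n\geq2$ and positive sectional curvature. There are $c,\lambda_*>0$ such that every convex domain with diameter $D$ and $\lambda_1\geq\lambda_*$ satisfies
\begin{equation*}
\gamma\geq\frac{3\pi^2}{D^2}+c\min\left\{\lambda_1D^2,\sqrt{\lambda_1}\right\}.
\end{equation*}
The constants can be chosen uniformly for $g$ in a $C^\infty$-compact set of positively curved metrics.
\end{restatable}

Thus \cref{eq:FG} holds for every convex domain of sufficiently small diameter or volume, with no pinching assumption and no restriction on its shape. The constant $3\pi^2$ cannot be increased on any such $M$ (\Cref{cor:limit}). On the round sphere, a gap of order $\sqrt{\lambda_1}$ goes back to F.-Y.~Wang \cite{Wang}.

Khan, Nguyen, Tuerkoen and Wei \cite{KNTW} studied whether gap bounds persist when the metric is perturbed. They proved that the weaker bound $\pi^2/D^2$ persists near the round two-sphere. In \Cref{sec:examples} we obtain the sharp constant in all dimensions.

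\begin{restatable}{thm}{roundthm}\label{thm:round}
For each $n\geq2$, the round metric on $\mathbb{S}^n$ has a $C^\infty$-neighborhood such that, for every metric in it, every convex domain satisfies $\gamma>3\pi^2/D^2$.
\end{restatable}

To our knowledge, these are the first manifolds of non-constant curvature on which \cref{eq:FG} is known for all convex domains. Finally, the small-diameter case of \Cref{thm:main} is a local statement, and in it positive curvature cannot be relaxed to non-negative curvature.

\begin{restatable}{thm}{flatthm}\label{thm:flat}
For each $n\geq3$ there is a smooth metric of non-negative sectional curvature near $0\in\R^n$ for which every neighborhood of $0$ contains a convex domain with $\gamma<3\pi^2/D^2$.
\end{restatable}

The new step is the modulus of concavity. If $u$ is the ground state, curvature enters the maximum principle through the term $\tr\big(R(\cdot,e)e\circ\nabla^2u\big)/u$, as already seen in \cite{KNTW}. This term has no sign. We split it into a part with a favorable sign and a weighted divergence, and we cancel the divergence by adding a corrector to the modulus. The use of correctors is borrowed from homogenization \cite{Evans}. The resulting modulus is unbounded near $\partial\Omega$. We absorb this by weighting the modulus of continuity with a Lyapunov function, a device familiar from coupling arguments \cite{EGZ}. The two-point maximum principle itself is that of \cite{AC}, and the deformation of the domain follows \cite{SWYY}.

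\section{Preliminaries}
Until \Cref{sec:examples}, $M$ is closed and its sectional curvature lies in $[\kappa,\kappa_1]$ with $\kappa>0$. The letter $C$ denotes constants depending only on $(M,g)$, and subscripts on it such as $C_\eta$ record further dependence. The constants $C_0$ and $C_1$ are fixed below and depend only on $(M,g)$. All constants depend on $g$ only through $\kappa$, the injectivity radius and bounds on derivatives of the curvature, or else come from compactness arguments in which we let the metric vary. This gives the uniformity in \Cref{thm:main}.

\subsection{Convex domains}
Call a convex domain \textit{regular} if its boundary is smooth with positive definite second fundamental form, and its closure lies in a small strongly convex ball (or, on the round sphere, in an open hemisphere). Geodesic segments in its closure meet the boundary only at their endpoints, and do so transversally.

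\begin{proposition}\label{prop:exhaust}
Let $\Omega$ be a convex domain of sufficiently small diameter, or any convex domain of the round sphere. Then $\Omega$ is an increasing union of regular domains of strictly smaller diameter, whose eigenvalues converge to those of $\Omega$. In the first case these can be taken to be sublevel sets of a smooth exhaustion function with positive definite Hessian.
\end{proposition}
\begin{proof}
In the first case $\dist(\cdot,\partial\Omega)$ is concave \cite[Theorem 1.10]{CG}. Hence $-\log\dist(\cdot,\partial\Omega)+\dist(\cdot,p)^2$, with $p\in\Omega$, is a strictly convex exhaustion function. By \cite{GW} it can be uniformly approximated by smooth strictly convex functions. In the second case $\Omega$ lies in an open hemisphere, and central projection reduces the claim to $\R^n$. The diameters are smaller because geodesics can be prolonged inside $\Omega$. Convergence of the eigenvalues follows from the min-max principle.
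\end{proof}

\begin{proposition}\label{prop:compact}
Let metrics $g_j$ converge smoothly to the round metric on $\mathbb{S}^n$, or locally smoothly to a Euclidean metric on $\R^n$. Let $\Omega_j$ be $g_j$-convex domains in a fixed compact set, with $\lambda_1(\Omega_j)$ bounded. Along a subsequence, $\overline{\Omega}_j$ converges in the Hausdorff sense to the closure of a convex domain $\Omega_\infty$. Each compact subset of $\Omega_\infty$ lies in $\Omega_j$ for large $j$, and $\lambda_i(\Omega_j)\to\lambda_i(\Omega_\infty)$ for all $i$.
\end{proposition}
\begin{proof}
Let $K$ be a Hausdorff limit. It is convex, since limits of minimizing geodesics are minimizing. The normalized ground states are bounded in $H^1$, so a subsequence converges in $L^2$ to a nonzero function supported in $K$. Hence $K$ has nonempty interior $\Omega_\infty$.

At each point of $\partial\Omega_j$ there is a supporting geodesic half-ball of fixed radius that misses $\Omega_j$ \cite[Section 1]{CG}. So $K$ is not the whole space, and $\partial\Omega_j$ cannot accumulate at a point of $\Omega_\infty$. This gives the claim about compact subsets, and with it $\limsup\lambda_i(\Omega_j)\leq\lambda_i(\Omega_\infty)$. Conversely, weak $H^1$ limits of eigenfunctions vanish outside $K$. They lie in $H^1_0(\Omega_\infty)$ because $\partial\Omega_\infty$ is Lipschitz, and the opposite inequality follows.
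\end{proof}

We also use three facts about bounded convex domains in Euclidean space.
\begin{enumerate}
\item[(E1)] The logarithm of the ground state of a smooth strictly convex domain has negative definite Hessian \cite{AC}.
\item[(E2)] $\lambda_1\big(\frac12(K_0+K_1)\big)\leq\frac12\big(\lambda_1(K_0)+\lambda_1(K_1)\big)$ \cite{BL}.
\item[(E3)] For $n\geq2$, inequality \eqref{eq:FG} is strict. Indeed $\gamma\geq3\pi^2/D^2+c(n)\,\mathrm{width}^6/D^8$ \cite{ABF}.
\end{enumerate}

\subsection{The ground-state Laplacian}
Let $\Omega$ be regular, let $\lambda=\lambda_1$, and let $u$ be the ground state with $\max u=u(x_0)=1$. Put
\begin{equation*}
w=-\log u,\quad X=-\nabla w,\quad H=-\nabla^2w,\quad \Lambda=\lambda+|X|^2,\quad T=H+2X\otimes X,
\end{equation*}
and $r=\dist(x_0,\cdot)$. For symmetric tensors, $A:H$ is the trace of the product and $|H|$ is the operator norm. The operator $L=\Delta+2\nabla_X$ is symmetric for the measure $u^2\,d\mathrm{vol}$. The eigenvalue equation and Bochner's formula give
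\begin{equation}\label{eq:basic}
\tr H=-\Lambda,\qquad \tr T=-Lw=|X|^2-\lambda,\qquad \Delta X+2\nabla_XX=\Ric(X).
\end{equation}

Near $\partial\Omega$, the function $u$ is a smooth positive multiple of the distance to the boundary. Hence $|X|\to\infty$ there, and $H$ is negative definite in a collar, uniformly along smooth families of regular domains. If $u_2$ is a second eigenfunction, then $f=u_2/u$ is smooth on $\overline\Omega$, has vanishing normal derivative, and satisfies $Lf=-\gamma f$ \cite{SWYY}.

\subsection{Functions of two points}
For $x\neq y$ in $\Omega$, let $d$ be their distance and let $e$ be the unit tangent of the geodesic from $x$ to $y$. Identify the tangent spaces along this geodesic by parallel transport, and complete $e$ to an orthonormal basis by $e_1,\dots,e_{n-1}$. We write
\begin{equation*}
[h]=\tfrac12\big(h(x)+h(y)\big),\qquad Z=\langle X(y)-X(x),e\rangle,\qquad W=X(y)-X(x)-Ze .
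\end{equation*}
An upper bound on $Z$ is a \textit{modulus of concavity} for $\log u$. At either endpoint, let $A=\langle R(\cdot,e)e,\cdot\rangle$, so that $\kappa(g-e\otimes e)\leq A\leq\kappa_1g$.

For $\iota\in\{0,1\}$, define vectors on $\Omega\times\Omega$ by $\xi_i=e_i\oplus e_i$ for $i<n$, by $\xi_n=(1-2\iota)e\oplus e$, and by $\mathbf X=X(x)\oplus X(y)$. Set
\begin{equation*}
\cL F=\sum_{i=1}^n\nabla^2F(\xi_i,\xi_i)+2\nabla_{\mathbf X}F .
\end{equation*}
The choice $\iota=0$ is parallel coupling and $\iota=1$ is reflection coupling. In both cases $\cL F\leq0$ at an interior maximum, $\cL$ acts as $L$ on functions of $x$ alone or $y$ alone, and
\begin{equation*}
\cL(FG)=F\cL G+G\cL F+2\sum_i(\xi_iF)(\xi_iG).
\end{equation*}
We have $\xi_id=0$ for $i<n$ and $\xi_nd=2\iota$. Therefore
\begin{equation}\label{eq:radial}
\cL\phi(d)=4\iota\phi''+(2Z+\tau)\phi',\qquad \tau=\sum_{i<n}\nabla^2d(\xi_i,\xi_i).
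\end{equation}
The second variation formula gives $-Cd\leq\tau\leq0$ for small $d$. Differentiating $Z=\langle\nabla d,\mathbf X\rangle$ and using \cref{eq:basic}, we find
\begin{equation}\label{eq:LZ}
\cL Z=\Ric(X,e)\Big|_x^y+\sum_{i<n}\Big(2\nabla^2d(H_xe_i\oplus H_ye_i,\xi_i)+\langle\nabla^2_{\xi_i,\xi_i}\nabla d,\mathbf X\rangle\Big)+2\nabla^2d(\mathbf X,\mathbf X).
\end{equation}
There is no term with $i=n$, because $\nabla d$ is parallel when $x$ and $y$ slide along their geodesic.

\begin{proposition}\label{prop:LZ}
Suppose that $\diam\Omega<D$ with $D$ small, that $\lambda\geq1$, and that $|H|\leq n\Lambda$. Then
\begin{equation}\label{eq:LZbound}
\cL Z\geq\frac{|W|^2}{d}-d\,[A:H+A:T]-C|Z|-Cd\big([\Lambda]^{1/2}+D[\Lambda]\big).
\end{equation}
Moreover, let $a$ be a smooth function of $(x,e)$ or of $(y,e)$ with bounded $C^2$ norm. Then $\xi_ia=O(1)$ and $\cL a=O\big([\Lambda]^{1/2}+|W|/d\big)$.
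\end{proposition}
\begin{proof}
For $a_0,a_1\perp e$, let $a_t=(1-t)a_0+ta_1$. The Jacobi field with these end values differs from $a_t$ by $O(d^2)$, so the index form gives
\begin{equation*}
\nabla^2d(a_0\oplus a_1,a_0\oplus a_1)=\frac{|a_1-a_0|^2}{d}-d\int_0^1A(a_t,a_t)\,dt+O\big(d^2(|a_0|^2+|a_1|^2)\big),
\end{equation*}
where $A$ may be evaluated at either endpoint. Components along $e$ lie in the kernel of $\nabla^2d$. By polarization and the convexity of the form $A\geq0$, the terms of \cref{eq:LZ} containing $\nabla^2d$ add up to at least
\begin{equation*}
2|W|^2/d-2d\,[A:H+A(X,X)]-Cd^2[\Lambda].
\end{equation*}
Note that $2A:H+2A(X,X)=A:H+A:T$.

Next, move $(x,y)$ along the geodesic of $M\times M$ with initial velocity $\xi_i$, $i<n$, and transport $X(x)$ and $X(y)$ in parallel. In a parallel frame along $x(t)$, let $h(t)=\exp_{x(t)}^{-1}y(t)$, and let $V(t)$ be the difference of the two transported vectors. These are smooth in $t$ and in the initial data, and they are constant in $t$ when $x=y$. So the first two derivatives of $h$ are $O(d)$, those of $h/|h|$ are $O(1)$, and those of $V$ are $O(d[\Lambda]^{1/2})$. Hence
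\begin{equation*}
\langle\nabla^2_{\xi_i,\xi_i}\nabla d,\mathbf X\rangle=\langle V,h/|h|\rangle''(0)=O\big(|W|+|Z|+d[\Lambda]^{1/2}\big).
\end{equation*}
The Ricci term obeys the same bound. Since $C|W|\leq|W|^2/d+C^2d$, we obtain \cref{eq:LZbound}.

For the last claim, we have just bounded two derivatives of $e=h/|h|$ along $\xi_i$ for $i<n$. Along $\xi_n$ the vector $e$ is parallel. Along $\mathbf X$ its derivative is $W/d+O([\Lambda]^{1/2})$.
\end{proof}

\section{Main Results}\label{sec:main}
\subsection{Moduli of continuity}
We first record the principle of \cite{AC,JJ}, for a modulus that may depend on position as well as distance.

\begin{proposition}\label{prop:heat}
Let $\Omega$ be regular and take $\iota=1$. Let $\Theta$ be continuous on $\overline\Omega\times\overline\Omega$ and smooth off the diagonal, with $\Theta\geq cd$ for some $c>0$. Suppose that, off the diagonal, $\Theta$ has positive outward normal derivative in each variable and satisfies $\cL\Theta\leq-\Gamma\Theta$ in the interior. Then $\gamma\geq\Gamma$.
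\end{proposition}
\begin{proof}
The function $f(x,t)=e^{-\gamma t}u_2(x)/u(x)$ solves $\partial_tf=Lf$ with Neumann data. Choose $B>0$ with $f(y,0)-f(x,0)\leq B\Theta$. For $\eps>0$ put
\begin{equation*}
Q=f(y,t)-f(x,t)-Be^{-\Gamma t}\Theta(x,y)-\eps(1+t).
\end{equation*}
Then $Q<0$ at $t=0$ and on the diagonal. A first zero of $Q$ is a spatial maximum. It cannot lie on the boundary, where the outward derivative of $Q$ is negative. In the interior it would give $0\leq\partial_tQ-\cL Q\leq-\eps$. So $Q<0$ for all time. Letting $\eps\to0$, the oscillation of $f$ is $O(e^{-\Gamma t})$. Since $f$ is not constant in $x$, we conclude that $\gamma\geq\Gamma$.
\end{proof}

Our one-dimensional comparison functions perturb those of \cite{AC}. For $0\leq\beta\leq1$ and $0\leq d<\pi/k$, let
\begin{equation*}
\omega_{k,\beta}(d)=-2k\tan\frac{kd}{2}-\beta k\sin kd,\qquad \zeta_{k,\beta}(d)=z+\frac{\beta z^3}{6},\qquad z=\sin\frac{kd}{2}.
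\end{equation*}

\begin{proposition}\label{prop:model}
The functions $\omega=\omega_{k,\beta}$ and $\zeta=\zeta_{k,\beta}$ satisfy $\omega'\leq0$, $|\omega|\leq d(|\omega'|+2k^2)$, $\zeta'>0$, $d\zeta'\leq3\zeta$, and
\begin{equation*}
4\omega'+\omega^2\geq-4(1+\beta)k^2,\qquad 4\omega''+2\omega\omega'\leq10\beta k^4d,\qquad 4\zeta''+2\omega\zeta'\leq-\Big(3+\frac\beta2\Big)k^2\zeta .
\end{equation*}
\end{proposition}
\begin{proof}
The first four claims follow from $\omega'=-k^2\sec^2(kd/2)-\beta k^2\cos kd$ and from $t\leq\tan t\leq t\sec^2t$. The next two follow from the identity
\begin{equation*}
4\omega'+\omega^2=k^2\big(-4+4\beta-8\beta\cos kd+\beta^2\sin^2kd\big)
\end{equation*}
and its derivative. For the last, $4\zeta''+2\omega\zeta'=-k^2\big(3\zeta+\beta z+\beta^2z^3(1-z^2)\big)$ and $z\geq\zeta/2$.
\end{proof}

\subsection{Correctors}\label{ssec:corr}
In this subsection and the next, $D$ is any number larger than $\diam\Omega$, and
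\begin{equation*}
\sigma=D\sqrt\lambda .
\end{equation*}
We treat small, thin domains. Each statement is asserted when $D+1/\sigma$ is small enough in terms of $(M,g)$ and the auxiliary parameters. We write $o(1)$ for a quantity that tends to zero with $D+1/\sigma$, uniformly in the domain and the points, when those parameters are fixed. In particular $\lambda\to\infty$, and $\sigma\leq D\sqrt\Lambda$ everywhere.

Let $C_0=3n(n+2)\kappa_1$. For now we assume that
\begin{equation}\label{eq:hyp}
H\leq C_0w\,g\quad\text{in }\Omega .
\end{equation}
This assumption will be removed in \Cref{prop:small}.

\begin{proposition}\label{prop:apriori}
Under \cref{eq:hyp},
\begin{equation*}
w\leq2D\sqrt\Lambda,\qquad Lr^2\leq2n-2w,\qquad |H|\leq n\Lambda,\qquad Z\leq4C_0Dd\,[\Lambda]^{1/2}.
\end{equation*}
Moreover, the ball of radius $\Lambda(x)^{-1/2}/(2n)$ about $x$ lies in $\Omega$, and on it $\Lambda\leq4\Lambda(x)$ and $|w-w(x)|\leq1$.
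\end{proposition}
\begin{proof}
Along unit speed geodesics, $w''+C_0w\geq0$. On a geodesic issuing from $x_0$, the Wronskian of $w$ with $\sin(\sqrt{C_0}\,r)$ is monotone and starts at $0$. This gives
\begin{equation*}
\partial_rw\geq\sqrt{C_0}\cot(\sqrt{C_0}\,r)\,w\geq\frac{w}{2r}.
\end{equation*}
The first two claims follow, since $Lr^2=\Delta r^2-4r\partial_rw$ and $\nabla^2r^2\leq2g$. Hence $H\leq\Lambda g$, and $\tr H=-\Lambda$ gives $|H|\leq n\Lambda$. Sturm comparison on the geodesic from $x$ to $y$ gives $\int w\leq2d[w]$, so $Z=\int H(e,e)\leq2C_0d[w]$.

Finally, $\Lambda^{-1/2}$ tends to $0$ at $\partial\Omega$, and its gradient has length at most $|HX|\Lambda^{-3/2}\leq n$. This and $|\nabla w|\leq\sqrt\Lambda$ give the last claim.
\end{proof}

Fix an orthonormal frame $E_1,\dots,E_n$ that is parallel along geodesics from $x_0$. For a symmetric form $0\leq A\leq\kappa_1g$, put $a_{pq}=A(E_p,E_q)-C_0\delta_{pq}$. The next proposition shows that $A:T$ can be cancelled up to an arbitrarily small multiple of $\Lambda$.

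\begin{proposition}\label{prop:corr}
There is a constant $C_1$ with the following property. For each $\eps\in(0,1)$ there is $K=K(\eps)>0$ such that, under \cref{eq:hyp}, there are $\psi_{pq}\in C^\infty(\overline\Omega)$ with
\begin{equation*}
|\psi_{pq}|\leq\eps\sigma,\qquad|\nabla\psi_{pq}|\leq\eps\sigma\sqrt\Lambda .
\end{equation*}
Together with $U=C_0w+\sigma+K\lambda r^2/\sigma$, they satisfy
\begin{equation}\label{eq:corr}
A:T+LU\leq C_1\lambda,\qquad A:T+LU+\sum_{p,q}a_{pq}L\psi_{pq}\leq\eps\Lambda
\end{equation}
at every point and for every symmetric form $0\leq A\leq\kappa_1g$ at that point.
\end{proposition}
\begin{proof}
Write $a=A-C_0g$. By \cref{eq:basic} and \Cref{prop:apriori},
\begin{equation}\label{eq:LU}
A:T+LU\leq a:T+\frac{K\lambda}{\sigma}(2n-2w).
\end{equation}
We have $|T|\leq(n+2)\Lambda$. Where $|X|^2\geq2\lambda$ we also have $\tr T\geq\Lambda/3$, so $a:T\leq0$ there by the choice of $C_0$. Elsewhere $a:T\leq C\lambda$. Since $K/\sigma=o(1)$, the first inequality in \cref{eq:corr} holds with $C_1$ independent of $\eps$.

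\paragraph{Step 1, a bounded divergence}
Let $\eta>0$ be small. Choose a smooth, compactly supported $\vartheta:[0,\infty)\to[0,1]$ with $\vartheta=1$ on $[0,2]$ and $|t\vartheta'(t)|\leq\eta$, and evaluate it at $|X|^2/\lambda$. Define
\begin{equation*}
F_{pq}=\vartheta\,\langle X,E_p\rangle E_q,\qquad B_{pq}=u^{-2}\operatorname{div}(u^2F_{pq}).
\end{equation*}
These are compactly supported in $\Omega$, with $|F_{pq}|\leq C_\eta\sqrt\lambda$ and $|B_{pq}|\leq C_\eta\lambda$. Since $|X||\nabla\vartheta|\leq2\eta|H|$,
\begin{equation*}
B_{pq}=\vartheta\,T(E_p,E_q)+O\big(\eta\Lambda+\sqrt\Lambda\big).
\end{equation*}
As $(1-\vartheta)\,a:T\leq0$, it follows that
\begin{equation}\label{eq:aB}
a:T\leq\sum a_{pq}B_{pq}+(C\eta+o(1))\Lambda .
\end{equation}

\paragraph{Step 2, the resolvent equation}
Let $N$ be large and put $\mu=N\lambda/\sigma$. We drop the indices $p,q$. Solve $(-\Delta-\lambda+\mu)\varphi=uB$ with Dirichlet data, and set $\psi=\varphi/u\in C^\infty(\overline\Omega)$. Then
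\begin{equation*}
\mu\psi-L\psi=B .
\end{equation*}
The operator $-\Delta-\lambda+\mu$ has positive principal eigenvalue, so comparison with multiples of $u$ gives $|\psi|\leq\|B\|_\infty/\mu\leq C_\eta\sigma/N$. Hence $|L\psi|\leq C_\eta\lambda$. On the ball of \Cref{prop:apriori} the drift is at most $4\Lambda(x)^{1/2}$, so the scaled interior gradient estimate gives
\begin{equation*}
|\nabla\psi|\leq C\big(\Lambda^{1/2}\|\psi\|_\infty+\Lambda^{-1/2}\|L\psi\|_\infty\big)\leq C_\eta(\sigma/N+1)\sqrt\Lambda .
\end{equation*}
Fix $N$, depending on $\eps$ and $\eta$, so large that the two stated bounds on $\psi$ hold and $\|F\|_\infty^2/(4\mu)\leq\sigma$.

\paragraph{Step 3, smallness of $\mu\psi$}
Multiply the equation by $\psi^{2m-1}u^2$ and integrate by parts:
\begin{align*}
\mu\int\psi^{2m}u^2&=-(2m-1)\int\psi^{2m-2}\big(|\nabla\psi|^2+\langle F,\nabla\psi\rangle\big)u^2\\
&\leq(2m-1)\frac{\|F\|_\infty^2}{4}\int\psi^{2m-2}u^2 .
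\end{align*}
So the even moments of $\psi$ are dominated by those of a Gaussian of variance $\sigma$, and
\begin{equation*}
\int e^{\psi^2/(4\sigma)}u^2\leq\sqrt2\int u^2\leq CD^n .
\end{equation*}
On the ball of radius $\Lambda(x)^{-1/2}/(2n\sigma)$ about $x$, both $\psi$ and $w$ differ from their values at $x$ by at most $1$. Restricting the integral to this ball gives, at $x$,
\begin{equation*}
\frac{(|\psi|-1)_+^2}{4\sigma}\leq2w+C+n\log\big(\sigma^2\sqrt{\Lambda/\lambda}\big).
\end{equation*}
Thus $\psi^2\leq C\sigma(w+\log\sigma+\Lambda/\lambda)$, and
\begin{equation}\label{eq:mupsi}
\mu|\psi|\leq\eta\lambda+\frac{N^2\lambda\psi^2}{4\eta\sigma^2}\leq(\eta+o(1))\Lambda+\frac{CN^2}{\eta}\,\frac{\lambda}{\sigma}\,w .
\end{equation}

Now $B_{pq}+L\psi_{pq}=\mu\psi_{pq}$. Combine \cref{eq:LU,eq:aB,eq:mupsi}, taking $K$ to be a large multiple of $N^2/\eta$ so that the terms containing $w$ have a non-positive sum. The left side of the second inequality in \cref{eq:corr} is then at most $(C\eta+o(1))\Lambda$. It suffices to have chosen $\eta$ to be a small multiple of $\eps$.
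\end{proof}

\subsection{Moduli of concavity}
We prove two moduli at once. The first gives a gap of order $\sqrt\lambda$. The second gives the sharp constant in the range $\lambda D^4\leq\nu$, where the first is too weak. Put $b_0=\sqrt{\kappa/8}$.

\begin{proposition}\label{prop:concave}
Assume \cref{eq:hyp}.
\begin{enumerate}
\item There is a constant $K_1$ such that
\begin{equation*}
Z\leq-b_0\sqrt\lambda\,d+d\big(K_1\sigma+C_0[w]\big).
\end{equation*}
\item Given $\nu>0$ and $\delta\in(0,1)$, put $b_1=\min\{\kappa/40,\pi^4/\nu\}$, $k=\pi/D$ and $\beta=b_1\lambda/k^4$. There is $K_2=K_2(\delta)$ such that, if $\lambda D^4\leq\nu$, then $\beta\leq1$ and
\begin{equation*}
Z\leq\omega_{k,\beta}(d)+d\big(4C_1\delta^2\sigma^2+K_2\sigma+C_0[w]\big).
\end{equation*}
\end{enumerate}
\end{proposition}
\begin{proof}
We begin by choosing the coupling and three functions $\omega,\alpha,\theta$ of $d$.

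\paragraph{Case 1, parallel coupling}
Take $\iota=0$, $\omega=-b_0\sqrt\lambda\,d$, $\alpha\equiv1$, $\theta\equiv0$ and $\delta=1$.

\paragraph{Case 2, reflection coupling}
Take $\iota=1$ and $\omega=\omega_{k,\beta}$. Fix a smooth nondecreasing $\alpha_0$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
\begin{equation*}
\alpha(d)=\alpha_0\Big(\frac{d}{\delta D}\Big),\qquad\theta(0)=0,\qquad\theta'(d)=C_1\lambda\delta D\int_d^\infty\big(1-\alpha(s/2)\big)\,ds .
\end{equation*}
Here $\theta'\leq4C_1\delta^2\sigma^2\leq4C_1\sqrt{\nu\lambda}$.

\medskip
In both cases $\omega'\leq0\leq\theta'$. By \Cref{prop:model} and $k^2=\pi^2\lambda/\sigma^2$,
\begin{equation}\label{eq:ode}
4\iota\omega''+2\omega\omega'\leq\tfrac\kappa4\lambda d,\qquad|\omega|\leq d|\omega'|+o(1)\lambda d,\qquad4\iota\theta''\leq-C_1(1-\alpha)\lambda d .
\end{equation}
Apply \Cref{prop:corr} with $\eps$ a small multiple of $\delta$. Let $j(d)=d\,\alpha(d)$, so that $|j'|\leq C$. Let $\Psi=\sum a_{pq}\psi_{pq}$, evaluated at each endpoint with $A=\langle R(\cdot,e)e,\cdot\rangle$. For small $\eps$, both $|\Psi|$ and $|j'\Psi|$ are at most $\sigma/2$. Define
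\begin{equation*}
\Phi=\omega+\theta+d\,[U]+j\,[\Psi],\qquad Y=\theta'+[U]+j'[\Psi].
\end{equation*}
Then $\Phi\geq\omega+\sigma d/2$ and $0\leq Y\leq C_{\eps,\nu}[\Lambda]^{1/2}$. Since $U\leq C_0w+(K+1)\sigma$, it suffices to prove that $Z\leq\Phi$.

Suppose not. The function $\Phi$ is bounded below. As $d\to0$ we have $\limsup(Z-\Phi)\leq0$, because $H$ is bounded above on $\Omega$. If $x$ or $y$ tends to $\partial\Omega$ while $d$ stays away from $0$, then $Z\to-\infty$ by transversality. So $Z-\Phi$ has a positive maximum at an interior pair $x\neq y$. At this pair, \Cref{prop:apriori} and \cref{eq:ode} give
\begin{equation}\label{eq:Zrange}
\omega+\frac{\sigma d}{2}\leq Z\leq4C_0Dd\,[\Lambda]^{1/2},\qquad|Z|\leq d|\omega'|+o(1)d[\Lambda].
\end{equation}

We first bound $\cL Z$ from below. The derivative of $Z-\Phi$ in the direction $(-e)\oplus e$ vanishes. Since $|\nabla U|\leq C_\eps\sqrt\Lambda$ and $d|\nabla\psi_{pq}|\leq D^2\Lambda$, this reads
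\begin{equation*}
[H(e,e)]=\omega'+Y+o(1)[\Lambda]=\omega'+o(1)[\Lambda].
\end{equation*}
From $A\geq\kappa(g-e\otimes e)$ and $H-C_0wg\leq0$ we get
\begin{equation*}
A:H\leq\kappa\big(\tr H-H(e,e)\big)+Cw=-\kappa\Lambda-\kappa H(e,e)+o(1)\Lambda .
\end{equation*}
Inserting these facts and \cref{eq:Zrange} into \cref{eq:LZbound} yields
\begin{equation}\label{eq:lower}
\cL Z\geq\frac{|W|^2}{d}+(\kappa-o(1))\,d[\Lambda]-d\,[A:T]-Cd|\omega'| .
\end{equation}

Next we bound $\cL\Phi$ from above. By \cref{eq:radial} and the product rule,
\begin{align*}
\cL\Phi={}&4\iota(\omega''+\theta'')+(2Z+\tau)(\omega'+Y)+d\,[LU]+j\,\cL[\Psi]\\
&+4\iota\big(\xi_n[U]+j''[\Psi]+j'\xi_n[\Psi]\big).
\end{align*}
Use the lower bound on $Z$ against $\omega'\leq0$, and the upper bound against $Y\geq0$. With $-Cd\leq\tau\leq0$, this gives
\begin{equation*}
(2Z+\tau)(\omega'+Y)\leq2\omega\omega'-(\sigma-C)\,d|\omega'|+o(1)d[\Lambda].
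\end{equation*}
The last part of \Cref{prop:LZ}, applied to the coefficients $a_{pq}$, gives
\begin{align*}
j\,\cL[\Psi]&\leq j\Big[\sum a_{pq}L\psi_{pq}\Big]+C\sigma\big(d[\Lambda]^{1/2}+|W|\big)\\
&\leq j\Big[\sum a_{pq}L\psi_{pq}\Big]+\frac{|W|^2}{d}+o(1)d[\Lambda],
\end{align*}
where we used $\sigma\leq D[\Lambda]^{1/2}$.

The remaining terms occur only in Case 2. There
\begin{equation*}
\xi_n[U]\leq-\tfrac12C_0Z+K\lambda d/\sigma\leq Cd|\omega'|+o(1)d[\Lambda].
\end{equation*}
Also $j'$ and $j''$ vanish unless $d\geq\delta D$, and $|j''|\leq C/(\delta D)$. Hence
\begin{equation*}
\big|j''[\Psi]\big|+\big|j'\xi_n[\Psi]\big|\leq\frac{Cd}{\delta D}\Big(\frac{\sigma}{\delta D}+\eps\sigma[\Lambda]^{1/2}\Big)\leq\Big(\frac{C\eps}{\delta}+o(1)\Big)d[\Lambda].
\end{equation*}

Finally, a convex combination of the two inequalities in \cref{eq:corr} gives
\begin{equation*}
\Big[A:T+LU+\alpha\sum a_{pq}L\psi_{pq}\Big]\leq\eps[\Lambda]+C_1(1-\alpha)\lambda .
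\end{equation*}
By \cref{eq:ode}, the last term is cancelled by $4\iota\theta''$. Subtracting our bound for $\cL\Phi$ from \cref{eq:lower}, we arrive at
\begin{equation*}
0\geq\cL(Z-\Phi)\geq\Big(\frac{3\kappa}{4}-\frac{C\eps}{\delta}-o(1)\Big)d[\Lambda]+(\sigma-C)\,d|\omega'|>0,
\end{equation*}
a contradiction.
\end{proof}

\begin{proposition}\label{prop:small}
Let $\Omega$ be any convex domain with $\diam\Omega\leq D$, and let $\sigma=D\sqrt{\lambda_1}$.
\begin{enumerate}
\item There are $D_0,\sigma_0>0$ such that $\gamma\geq b_0\sqrt{\lambda_1}$ whenever $D\leq D_0$ and $\sigma\geq\sigma_0$.
\item For each $\nu>0$ there are $D_1,\sigma_1,c_1>0$ such that $\gamma\geq3\pi^2/D^2+c_1\sigma^2$ whenever $D\leq D_1$, $\sigma\geq\sigma_1$ and $\lambda_1D^4<\nu$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \Cref{prop:exhaust} we may assume that $\diam\Omega<D$ and $\Omega=\{\phi<t_1\}$, where $\phi$ is smooth with positive definite Hessian and minimum $0$.

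We first prove \cref{eq:hyp}. Consider $\Omega_t=\{\phi<t\}$ for $0<t\leq t_1$, keeping $D$ fixed. Shrinking the domain only increases $\sigma$. As $t\to0$, the domains rescaled by $t^{-1/2}$ converge smoothly to a Euclidean ellipsoid. By (E1) and the uniform boundary collar, $H<0$ on $\Omega_t$ for small $t$. The set of $t$ for which \cref{eq:hyp} holds is closed. For such a $t$, letting $y\to x$ in the first part of \Cref{prop:concave} gives
\begin{equation*}
H\leq\big(C_0w-b_0\sqrt\lambda+K_1D\sqrt\lambda\big)g\leq\big(C_0w-\tfrac12b_0\sqrt\lambda\big)g .
\end{equation*}
As $H<0$ in a uniform collar, the set is also open. So \cref{eq:hyp} holds on $\Omega$.

Each modulus in \Cref{prop:concave} has the form $Z\leq\omega(d)+d(E+C_0[w])$ with a constant $E\geq0$. Suppose that $\zeta(0)=0$, $\zeta'>0$, $d\zeta'\leq3\zeta$ and $4\zeta''+2\omega\zeta'\leq-\Gamma\zeta$. Put
\begin{equation*}
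\Theta=\zeta(d)\,G,\qquad G=1+6C_0[r^2].
\end{equation*}
Then $1\leq G\leq2$. At the boundary, $d$ and $r^2$ increase in the outward direction, so $\Theta$ has positive normal derivatives. With $\iota=1$ we have $\cL G\leq12C_0(n-[w])$ and $\xi_nG\leq6C_0d$. Therefore
\begin{align*}
\cL\Theta&=G\big(4\zeta''+(2Z+\tau)\zeta'\big)+\zeta\,\cL G+4\zeta'\xi_nG\\
&\leq\big(-\Gamma+6E+6C_0[w]\big)\zeta G-12C_0[w]\zeta+C\zeta\\
&\leq-(\Gamma-6E-C)\,\Theta .
\end{align*}
By \Cref{prop:heat}, $\gamma\geq\Gamma-6E-C$.

For the first claim take $\zeta=d$. Then $\Gamma=2b_0\sqrt\lambda$ and $E=K_1D\sqrt\lambda$, and the claim follows. For the second take $\zeta=\zeta_{k,\beta}$. Since $\beta k^2=b_1\sigma^2/\pi^2$, \Cref{prop:model} gives
\begin{equation*}
\gamma\geq\frac{3\pi^2}{D^2}+\Big(\frac{b_1}{2\pi^2}-24C_1\delta^2\Big)\sigma^2-6K_2\sigma-C .
\end{equation*}
The constants $b_1$ and $C_1$ do not depend on $\delta$. We choose $\delta$ small and then $\sigma_1$ large.
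\end{proof}

\subsection{Domains of arbitrary diameter}
When $\lambda_1$ is large, positive curvature confines the low spectrum to a single small ball. We use the localization formula (see \cite{Simon})
\begin{equation}\label{eq:IMS}
\int|\nabla\varphi|^2=\sum_i\int|\nabla(\chi_i\varphi)|^2-\int\varphi^2\sum_i|\nabla\chi_i|^2,\qquad\text{where }\sum_i\chi_i^2=1 .
\end{equation}

\begin{proposition}\label{prop:localize}
For each small $\rho>0$ there is $c>0$ such that every convex domain with sufficiently large $\lambda=\lambda_1(\Omega)$ satisfies
\begin{equation*}
\lambda_1\big(\Omega\setminus\overline B(p,\rho)\big)\geq(1+c)\lambda\qquad\text{for some }p\in M .
\end{equation*}
\end{proposition}
\begin{proof}
Choose $c\in(0,1/2)$ so that
\begin{equation}\label{eq:c}
(1+2c)(1-c)^{-2}\cos^2(\sqrt\kappa\rho/4)<1 .
\end{equation}
Suppose that the claim fails for domains $\Omega_j$ with $\lambda_j=\lambda_1(\Omega_j)\to\infty$. We allow the metrics to vary along a smoothly convergent sequence, and we pass to subsequences freely.

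Apply \cref{eq:IMS} with a partition at scale $R\lambda_j^{-1/2}$, where $R=R(c)$ is large. It shows that every nonempty open $O\subset\Omega_j$ contains a point $p$ with
\begin{equation*}
\lambda_1\big(O\cap B(p,R\lambda_j^{-1/2})\big)\leq\lambda_1(O)+c\lambda_j .
\end{equation*}
Use this first with $O=\Omega_j$, to obtain $p_j$. Use it again with $O=\Omega_j\setminus\overline B(p_j,\rho)$, to obtain $p_j'$. The minimizing geodesics from $p_j$ to $p_j'$ in $\Omega_j$ converge to a minimizing geodesic $\mathsf c:[0,1]\to M$ of length at least $\rho$.

Call a bounded open convex set $K\subset T_zM$ a \textit{blow-up at $z$} if there are $z_j\to z$ such that, in a fixed chart, $z_j+\lambda_j^{-1/2}K'\subset\Omega_j$ for every compact $K'\subset K$ and all large $j$. By domain monotonicity, every blow-up has $\lambda_1(K)\geq1$. By \Cref{prop:compact}, there are blow-ups at $\mathsf c(0)$ and $\mathsf c(1)$ with $\lambda_1\leq1+2c$.

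Let $x,y$ be at distance $\ell>0$ and not cut points of each other. For $x',y'$ near them, let $m(x',y',t)$ be the point a fraction $t$ of the way along the unique minimizing geodesic from $x'$ to $y'$. This map is smooth, and it sends pairs in $\Omega_j$ into $\Omega_j$. Its differential in $x'$ sends $a$ to $P_ta=J(t)$, where $J$ is the Jacobi field with $J(0)=a$ and $J(1)=0$. The map $P_t$ preserves the splitting into tangential and normal parts, and Rauch's theorem gives
\begin{equation}\label{eq:Rauch}
|P_ta|\geq(1-t)|a|\ \text{ for all }a,\qquad|P_{1/2}a|\geq\frac{|a|}{2\cos(\sqrt\kappa\ell/2)}\ \text{ for normal }a .
\end{equation}
The same holds for the differential in $y'$. After rescaling by $\lambda_j^{1/2}$, the maps $m$ converge in $C^1_{\mathrm{loc}}$ to their differential. By the inverse function theorem, a surjective differential therefore carries blow-ups to blow-ups. We also use that $\lambda_1(PK)\leq|P^{-1}|^2\lambda_1(K)$ for an invertible linear map $P$, where $|\cdot|$ is the operator norm.

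First we move away from the cut locus. Take $x=\mathsf c(0)$, $y=\mathsf c(1/2)$ and $t=c$, and hold $y'$ at the midpoint of the geodesic from $p_j$ to $p_j'$. We obtain a blow-up $K_0$ at $\mathsf c(c/2)$ with $\lambda_1(K_0)\leq(1+2c)(1-c)^{-2}$. In the same way we obtain $K_1$ at $\mathsf c(1-c/2)$. These two points are not cut points of each other, and their distance is at least $\rho/2$.

Now apply $m$ to this pair, varying $x'$, $y'$, and also $t$ near $1/2$. Let $P$ and $Q$ be the differentials in $x'$ and $y'$, and let $\Pi$ denote projection orthogonal to $\mathsf c$. We find that
\begin{equation*}
K_*\times(-S,S),\qquad K_*=P\,\Pi K_0+Q\,\Pi K_1,
\end{equation*}
is a blow-up at $\mathsf c(1/2)$ for every $S>0$. Letting $S\to\infty$ gives $\lambda_1(K_*)\geq1$, where the eigenvalue is taken in dimension $n-1$. On the other hand $\lambda_1(\Pi K_i)\leq\lambda_1(K_i)$, because $K_i\subset\Pi K_i\times\R$. So \cref{eq:Rauch} and (E2), applied to $2P\,\Pi K_0$ and $2Q\,\Pi K_1$, bound $\lambda_1(K_*)$ by the left side of \cref{eq:c}. This is a contradiction.
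\end{proof}

\mainthm*
\begin{proof}
Write $\lambda=\lambda_1(\Omega)$ and assume that it is large. Take $\rho=D_0/8$, and let $p$ and $c$ be given by \Cref{prop:localize}. The set $\Omega'=\Omega\cap B(p,3\rho)$ is a convex domain with $\lambda_1(\Omega')\geq\lambda$. The first part of \Cref{prop:small}, with $D_0$ as the diameter bound, gives $\lambda_2(\Omega')\geq\lambda+b_0\sqrt\lambda$.

Choose $\chi_1^2+\chi_2^2=1$ with $\chi_1$ supported in $B(p,3\rho)$ and $\chi_2$ supported outside $\overline B(p,\rho)$. Apply \cref{eq:IMS} to those $\varphi\in H_0^1(\Omega)$ for which $\chi_1\varphi$ is orthogonal to the ground state of $\Omega'$. This is one linear condition, so the min-max principle gives
\begin{equation}\label{eq:sqrt}
\gamma\geq\min\{b_0\sqrt\lambda,c\lambda\}-C\geq\tfrac12b_0\sqrt\lambda .
\end{equation}
Put $\nu=(12\pi^2/b_0)^2$ and $\sigma=D\sqrt\lambda$.

\paragraph{Case 1, $\lambda D^4\geq\nu$}
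Then \cref{eq:sqrt} gives $\gamma\geq3\pi^2/D^2+b_0\sqrt\lambda/4$.

\paragraph{Case 2, $\lambda D^4<\nu$ and $\sigma\geq\sigma_1$}
Here $D\leq(\nu/\lambda)^{1/4}$ is small, and the second part of \Cref{prop:small} applies.

\paragraph{Case 3, $\lambda D^4<\nu$ and $\sigma<\sigma_1$}
We claim that $\gamma D^2\geq3\pi^2+c_2$ for some $c_2>0$ once $\lambda$ is large. Otherwise there is a sequence of such domains with $D\to0$ and $\limsup\gamma D^2\leq3\pi^2$. Rescale them to diameter $1$. Their first eigenvalues are then at most $\sigma_1^2$. By \Cref{prop:compact}, a subsequence converges to a Euclidean convex domain of diameter $1$ with gap at most $3\pi^2$. This contradicts (E3). Since $c_2/D^2\geq\sigma_1^2>\lambda D^2$ for small $D$, the proof is complete.
\end{proof}

\begin{corollary}\label{cor:limit}
Let $M$ be as in \Cref{thm:main}. For all sufficiently small $D_*>0$,
\begin{equation*}
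\inf\big\{\gamma(\Omega)\,(\diam\Omega)^2\;\big|\;\Omega\subset M\text{ convex},\ \diam\Omega\leq D_*\big\}=3\pi^2 .
\end{equation*}
\end{corollary}
\begin{proof}
Small diameter forces $\lambda_1\geq\lambda_*$, which gives the lower bound. For the upper bound, approximate a thin Euclidean box by a smooth domain $K\subset T_pM$ with positive definite second fundamental form. Then $\gamma D^2$ for $K$ is as close to $3\pi^2$ as we wish. For small $t$ the domain $\exp_p(tK)$ is convex, and its value of $\gamma D^2$ tends to that of $K$ as $t\to0$.
\end{proof}

\section{Nearly Round and Non-negatively Curved Metrics}\label{sec:examples}
\Cref{thm:main} leaves only domains with bounded first eigenvalue. Near the round metric we can treat these by compactness, provided that \cref{eq:FG} is strict on the sphere, including for nonsmooth domains.

\subsection{Example 1: Round spheres}
The following is a quantitative form of the two-point argument of \cite{SWW,DSW}. We include it to obtain a margin that depends only on the diameter.

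\begin{proposition}\label{prop:sphere}
For each $D\in(0,\pi]$ there is $\beta>0$ such that every convex domain of diameter $D$ in the unit sphere has $\gamma\geq(3+\beta/2)\pi^2/D^2$.
\end{proposition}
\begin{proof}
By \Cref{prop:exhaust}, we may take $\Omega$ regular with $\diam\Omega<D$. Put $k_*=\pi/D$, $m=n-1$, $s=\tan(d/2)$ and $\iota=1$. Choose $\beta\in(0,1]$ with $4\beta k_*^2+20\beta k_*^4\leq1/2$. We use two known facts. The ground state is log-concave \cite{LW}, so $Z\leq0$. Also $\lambda\geq\pi^2/(4\,\mathrm{inradius}^2)\geq k_*^2$, since the Ricci curvature and the mean curvature of the boundary are non-negative \cite{LY}.

On the unit sphere, for $a_0,a_1\perp e$ and $i<n$,
\begin{equation*}
\nabla^2d(a_0\oplus a_1,a_0\oplus a_1)=\frac{|a_1-a_0|^2}{\sin d}-s\big(|a_0|^2+|a_1|^2\big),\qquad\langle\nabla^2_{\xi_i,\xi_i}\nabla d,\mathbf X\rangle=-s^2Z .
\end{equation*}
To check the second identity, move the points along $x\cos t+e_i\sin t$ and $y\cos t+e_i\sin t$, transporting $\mathbf X$ in parallel. The even part of $\langle\nabla d,\mathbf X\rangle$ is $Z\cos t\,\sin d/\sin d(t)$, and $d''(0)=-2s$. It follows that $\tau=-2ms$. Since $\langle X(x),e\rangle^2+\langle X(y),e\rangle^2\geq Z^2/2$, \cref{eq:basic,eq:LZ} give
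\begin{equation}\label{eq:LZsphere}
\cL Z\geq m(1-s^2)Z+s\big(4\lambda+Z^2+4[H(e,e)]\big).
\end{equation}

For $0<k\leq k_*$, write $\omega=\omega_{k,\beta}$ and $\tilde\omega=\omega+ms$, and let $S(k)=\sup(Z-\tilde\omega)\geq0$. The function $S$ is continuous. It vanishes for small $k$, because then $\tilde\omega\geq0$. If $S(k_*)>0$, there are values of $k$ for which $S=S(k)$ is positive and arbitrarily small.

As in \Cref{prop:concave}, such a supremum is attained at an interior pair $x\neq y$. There $Z=\tilde\omega+S$ and $[H(e,e)]=\tilde\omega'$. Substitute these into \cref{eq:LZsphere,eq:radial}, using $2s'=1+s^2$:
\begin{equation*}
0\geq\cL(Z-\tilde\omega)\geq s\big(4\lambda+m^2+\omega^2+4\omega'\big)-(4\omega''+2\omega\omega')+S\big(2s\omega-2\omega'+sS\big).
\end{equation*}
By \Cref{prop:model} and $d\leq2s$, the right side is at least $s\big(\frac12-2S|\omega|\big)$. As $|\omega|$ is bounded for $d\leq\diam\Omega$, uniformly in $k\leq k_*$, this is positive for small $S$. We conclude that $S(k_*)=0$.

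Thus $2Z+\tau\leq2\omega_{k_*,\beta}$. By \Cref{prop:model}, we may apply \Cref{prop:heat} with $\Theta=\zeta_{k_*,\beta}(d)$ and $\Gamma=(3+\beta/2)k_*^2$.
\end{proof}

\subsection{Example 2: Nearly round spheres}
\roundthm*
\begin{proof}
Suppose not. Then there are metrics $g_j$ converging smoothly to the round metric, and $g_j$-convex domains $\Omega_j$ with $\gamma D^2\leq3\pi^2$. For large $j$ these metrics, together with their limit, form a compact set of positively curved metrics. So $\lambda_1(\Omega_j)$ is bounded by \Cref{thm:main}. \Cref{prop:compact} now produces a convex domain of the round sphere with $\gamma D^2\leq3\pi^2$, contrary to \Cref{prop:sphere}.
\end{proof}

\subsection{Example 3: Non-negative curvature}
For domains of small diameter, the proof of \Cref{thm:main} needs only \Cref{prop:small} and Case 3. It therefore applies near any point at which the sectional curvature is positive. The next example shows that strict positivity is needed.

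\flatthm*
\begin{proof}
Let $n=3$. In cylindrical coordinates $(s,r,\theta)$ near the origin, take the smooth metric
\begin{equation*}
g=ds^2+dr^2+h^2d\theta^2,\qquad h=r-\tfrac16(1+s^2)r^3 .
\end{equation*}
This is a warped product over a flat base. Its curvature operator is $0$ on the base plane and $-\nabla^2h/h$ on the mixed planes. Since
\begin{equation*}
-\nabla^2h=\begin{pmatrix}r^3/3&sr^2\\sr^2&(1+s^2)r\end{pmatrix}\geq0\qquad\text{for }s^2\leq\tfrac12,
\end{equation*}
the curvature is non-negative near the origin. The Hessians of $r^2$ and $r^2\pm s$ are $2\,dr^2+2rhh_r\,d\theta^2$ and $2\,dr^2+h(2rh_r\pm h_s)\,d\theta^2$, and these are non-negative near the origin. So
\begin{equation*}
\Omega_{\ell,\eps}=\{r<\eps,\ |s|+r^2<\ell/2\}
\end{equation*}
is convex for small $\ell$ and $\eps$. It lies between the cylinders of radius $\eps$ and lengths $\ell-2\eps^2$ and $\ell$. Its diameter tends to $\ell$ as $\eps\to0$.

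On these cylinders, the nonzero angular modes lie above the bottom of the spectrum by an amount of order $\eps^{-2}$. On functions independent of $\theta$, conjugation by $J=(h/r)^{1/2}$ turns $-\Delta$ into $-\Delta_0+\Delta_0J/J$, where $\Delta_0$ is the Euclidean Laplacian. The potential is $-(1+s^2)/3+O(\eps^2)$. By domain monotonicity, as $\eps\to0$ the gap of $\Omega_{\ell,\eps}$ tends to the Dirichlet gap of
\begin{equation*}
-\partial_s^2-\tfrac13(1+s^2)\qquad\text{on }(-\ell/2,\ell/2).
\end{equation*}
The mean of $s^2$ in the $i$th Dirichlet mode of this interval is $\ell^2\big(\frac1{12}-\frac1{2\pi^2i^2}\big)$. Perturbation theory therefore gives the limiting gap as
\begin{equation*}
\frac{3\pi^2}{\ell^2}-\frac{\ell^2}{8\pi^2}+O(\ell^6),
\end{equation*}
which is less than $3\pi^2/\ell^2$ for small $\ell$. We fix such an $\ell$ and then take $\eps$ small. For $n>3$, take the product of the metric with $\R^{n-3}$, and of the domain with a ball of radius $\eps$.
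\end{proof}

\section{Discussion and Future Work}
The modulus of continuity method does not require a log-concave ground state. It tolerates a defect proportional to $-\log u$, because the ground-state diffusion spends little time where $u$ is small. Some unbounded defect is necessary, since the Hessian of $\log u$ diverges logarithmically in the examples of \cite{Xia2}.

Several questions remain. On a positively curved manifold far from round, \Cref{thm:main} does not decide \cref{eq:FG} for domains with $\lambda_1<\lambda_*$. In particular, we have not proved it for large domains of $\mathbb{CP}^m$. The threshold $\lambda_*$ and the neighborhood in \Cref{thm:round} come partly from compactness and are not explicit. Finally, the Euclidean theorem of \cite{AC} allows a convex potential. Our correctors are built on the identity $\tr H=-\lambda-|X|^2$, so including a potential would require a new choice of local length scale.

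\end{document}
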